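\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}\def\T{\mathbb T}\def\Z{\mathbb Z}
\def\E{\mathbb E}\def\P{\mathbb P}\def\e{\varepsilon}
\def\cE{\mathcal E}\def\cL{\mathcal L}\def\cM{\mathcal M}\def\cN{\mathcal N}
\def\Ran{\operatorname{Ran}}

\begin{document}
\title[Action-angle variables for a Gaussian measure]{Action-angle variables for the invariant Gaussian measure of the cubic Szeg\H{o} equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37K15, 47B35, 35R60, 60G15}
\maketitle

\begin{quote}\small
\textsc{R\'esum\'e.} L'\'equation de Szeg\H{o} cubique pr\'eserve formellement une mesure gaussienne log-corr\'el\'ee, dont les r\'ealisations ne sont pas de carr\'e int\'egrable. Nous construisons des variables action-angle pour presque toute r\'ealisation. Dans ces variables, la mesure est un produit de lois exponentielles et uniformes, et le flot renormalis\'e est lin\'eaire. Nous en d\'eduisons sa d\'ecomposition ergodique et le comportement en grand temps de ses trajectoires.

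\medskip\noindent
\textsc{Abstract.} The cubic Szeg\H{o} equation formally preserves a log-correlated Gaussian measure, whose samples are not square integrable. We construct action-angle variables for almost every sample. In these variables the measure is a product of exponential and uniform laws, the renormalized flow is linear, and the field is recovered by an explicit series. As a consequence, the ergodic components of the flow are infinite dimensional tori. Almost every trajectory is almost periodic in the sense of Besicovitch, but is unbounded.
\end{quote}

\section{Introduction}

\subsection{The cubic Szeg\H{o} equation and its Gaussian measure}
Let $L^2_+$ be the Hardy space of the circle, with inner product $(u|v)=\sum_{n\ge0}\hat u(n)\overline{\hat v(n)}$, and let $\Pi:L^2\to L^2_+$ be the orthogonal projector. G\'erard and Grellier \cite{GG1} introduced the equation
\begin{equation}\label{szego}
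i\partial_tu=\Pi(|u|^2u).
\end{equation}
Its integrability rests on the antilinear Hankel operators
$$H_u(h)=\Pi(u\bar h),\qquad K_u=H_uT_z=T_z^*H_u,$$
where $T_z$ is the shift. In \cite{GG2} they showed that, for generic $u\in H^{1/2}\cap L^2_+$, the eigenvalues of $H_u^2$ and $K_u^2$ are action variables. This spectral transform was extended to all compact Hankel operators in \cite{GG3}, and to bounded ones with simple spectrum in \cite{GPT}. The flow itself was extended to $BMO\cap L^2_+$ by G\'erard and Koch \cite{GK}, and to $L^2_+$ by G\'erard and Pushnitski \cite{GP}, who also showed that it has no continuous extension to a Sobolev space of negative index.

Two conservation laws are
$$Q(u)=\|u\|_{L^2}^2,\qquad \cN(u)={\rm Tr}\,H_u^2=\sum_{n\ge0}(n+1)|\hat u(n)|^2 .$$
The second one makes the Gaussian measure $e^{-\cN(u)}du$ formally invariant. This measure is the law $\gamma$ of
$$u=\sum_{n\ge1}\frac{g_n}{\sqrt n}\,z^{n-1},$$
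where the $g_n$ are independent standard complex Gaussian variables. It lives on $\bigcap_{s>0}H^{-s}$, and $\gamma(L^2_+)=0$. Thus none of the above results applies, and $H_u$ does not even send the constant $1$ into $L^2_+$.

The equation has to be renormalized. On smooth solutions, multiplication by $e^{2itQ}$ turns (\ref{szego}) into
\begin{equation}\label{wick}
i\partial_tu=R(u):=\Pi(|u|^2u)-2Q(u)u ,
\end{equation}
whose energy is $\cE(u)=\|u\|_{L^4}^4-2Q(u)^2$. Let $R_n$ be the $n$th Fourier coefficient of $R$, and let $P_M$ be the projector on the first $M$ modes. Then $R_n(P_Mu)$ converges in $L^2(\gamma)$, see Subsection \ref{secL}, and we denote the limit by $R_n(u)$.

At this regularity, Burq, Thomann and Tzvetkov \cite{BTT} constructed weak solutions of the half-wave equation by compactness. For the Szeg\H{o} equation, Coe and Tolomeo \cite{CT} point out that only this weak form of invariance is available. Our purpose is to decide whether complete integrability survives on the support of $\gamma$, to compute $\gamma$ in action-angle variables, and to describe the long time dynamics.

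Questions of this type go back to McKean and Vaninsky \cite{MV}, who treated the Gibbs measure of the cubic Schr\"odinger equation. For the Benjamin--Ono equation, Tzvetkov \cite{Tz} posed the problem of extending the Birkhoff map to random data below the deterministic threshold. For the Schr\"odinger equation with white noise data, the recent preprint \cite{WN} builds coordinates from the Zakharov--Shabat operator with the noise as potential. We never apply a Lax operator to the Gaussian field. We start from random spectral data, and prove that the inverse spectral formula of \cite{GG2} has a limit, that this limit is Gaussian, and that it determines the data.

\subsection{The action-angle variables}
Let $(\Omega,\P)$ be the space of sequences $\omega=(p_j,q_j,\varphi_j,\theta_j)_{j\ge1}$ with independent coordinates, where $p_j,q_j$ are exponential variables of mean $1/j$ and $\varphi_j,\theta_j$ are uniform on $\T$. We call $p,q$ the actions and $\varphi,\theta$ the angles. The frequencies are
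$$\alpha_j=\sum_{i=1}^\infty(q_i-p_i)-\sum_{i<j}(p_i+q_i),\qquad \beta_j=\alpha_j-p_j .$$
Almost surely $\alpha_1>\beta_1>\alpha_2>\beta_2>\dots\to-\infty$. For $j,k\le N$ we set
\begin{equation}\label{rw}
\begin{aligned}
r_j^N&=\frac{p_j}{(\alpha_j-\alpha_{N+1})^{1/2}}\prod_{i\le N,\,i\ne j}\frac{\alpha_j-\beta_i}{\alpha_j-\alpha_i},\\
w_k^N&=p_k\,(\beta_k-\alpha_{N+1})^{1/2}\prod_{i\le N,\,i\ne k}\frac{\beta_k-\alpha_i}{\beta_k-\beta_i},
\end{aligned}
\end{equation}
and we denote by $r_j,w_k$ the limits as $N\to\infty$.

A \emph{chain of length} $n\ge0$ is a list $c=(j_0,k_1,j_1,\dots,k_n,j_n)$ of positive integers. Its largest entry is $m(c)$, and
$$\psi(c)=\sum_{l=0}^n\varphi_{j_l}+\sum_{l=1}^n\theta_{k_l},\qquad
\sigma(c)=\sum_{l=0}^n\alpha_{j_l}-\sum_{l=1}^n\beta_{k_l},$$
\begin{equation}\label{Ac}
A(c)=r_{j_0}\prod_{l=1}^n\frac{w_{k_l}\,r_{j_l}}{(\alpha_{j_{l-1}}-\beta_{k_l})(\alpha_{j_l}-\beta_{k_l})}.
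\end{equation}
We define $\Phi(\omega)=\sum_{n\ge 0}\Phi_n(\omega)z^n$ by
\begin{equation}\label{Phi}
\Phi_n(\omega)=\lim_{M\to\infty}\sum_{\substack{c\text{ of length }n\\ m(c)\le M}}A(c)\,e^{-i\psi(c)} .
\end{equation}
Finally, $\Omega$ carries the measure preserving linear flow
$$\mathcal T_t\,\omega=(p_j,\ q_j,\ \varphi_j+t\alpha_j,\ \theta_j-t\beta_j)_{j\ge1}.$$
Our main result is the following.

\begin{theorem}\label{main}
\begin{enumerate}
\item[(i)] Almost surely, the limits $r_j,w_k$ exist and are positive, and the limits (\ref{Phi}) exist.
\item[(ii)] The mapping $\Phi$ sends $\P$ to $\gamma$, and is one to one on a set of full measure. Hence it is an isomorphism of probability spaces.
\item[(iii)] For almost every $\omega$, the function $u(t)=\Phi(\mathcal T_t\omega)$ belongs to $C(\R,H^{-s})$ for every $s>0$, has real analytic Fourier coefficients, and solves (\ref{wick}).
\end{enumerate}
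\end{theorem}

The inverse of $\Phi$ is the action-angle map. We shall see that $\Phi(\omega)$ is a limit of rational functions $u^N$, and that the $\alpha_j$ and $\beta_j$ are the limits of the top eigenvalues of $H_{u^N}^2-2Q(u^N)$ and $K_{u^N}^2-2Q(u^N)$. The renormalized conservation laws are given by trace formulae.

\begin{theorem}\label{trace}
Let $u=\Phi(\omega)$ and $Q_j=p_1+\dots+p_j$. As $M\to\infty$, almost surely and in every $L^p(\Omega)$, $p<\infty$,
\begin{align*}
Q(P_Mu)-\sum_{n\le M}\frac1n&\longrightarrow\sum_{j\ge1}\Big(p_j-\frac1j\Big),\\
\cE(P_Mu)&\longrightarrow-\frac{\pi^2}3+\sum_{j\ge1}\big(2Q_{j-1}(q_j-p_j)+2p_jq_j-p_j^2\big).
\end{align*}
\end{theorem}

Consequently, a Gibbs measure whose density with respect to $\gamma$ depends on the renormalized mass and energy is also explicit in these variables, and its angles are still uniform and independent.

\subsection{Application to the long time dynamics}
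We first make sure that the linear flow describes every reasonable solution. A random process $v(t)$ with continuous Fourier coefficients is an \emph{admissible solution} if the laws of the $v(t)$ have densities bounded in $L^2(\gamma)$, uniformly in $t$, and if almost surely
\begin{equation}\label{integral}
\hat v(t,n)=\hat v(0,n)-i\int_0^tR_n(v(s))\,ds,\qquad t\in\R,\ n\ge0 .
\end{equation}

\begin{corollary}\label{unique}
Every admissible solution is almost surely given by $v(t)=\Phi\big(\mathcal T_t\Phi^{-1}(v(0))\big)$.
\end{corollary}

\begin{corollary}\label{longtime}
The ergodic components of $\gamma$ under this flow are the images by $\Phi$ of the Haar measures of the tori $\{p,q\text{ fixed}\}$. For $\gamma$-almost every datum, each $\hat u(t,n)$ is almost periodic in the sense of Besicovitch, with Fourier series $\sum_cA(c)e^{-i\psi(c)}e^{-it\sigma(c)}$. Moreover,
$$\sup_{t\in\R}|\hat u(t,0)|=\infty,\qquad \hat u(t,0)=O\big(\sqrt{\log\log|t|}\big)\quad\text{as }|t|\to\infty .$$
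\end{corollary}

Thus, in contrast with the finite energy solutions of \cite{GG2}, these solutions are not almost periodic in the sense of Bohr, even as distributions.

\begin{remark}
We do not prove that the $\alpha_j$ are also limits of renormalized eigenvalues of $H^2_{P_Mu}$, nor that the solutions of (\ref{wick}) with data $P_Mu$ converge. We expect both statements to hold.
\end{remark}

\subsection{Organization of the paper}
Section \ref{prelim} recalls the finite rank theory and proves two probabilistic estimates. In Section \ref{conv}, we pass to the limit in the inverse spectral formula. In Section \ref{law}, we identify the law of the limit and the equation it solves. The tool there is an integration by parts, which is a form of the classical KMS condition (see \cite{AS}), used as in Stein's characterization of the Gaussian law. Section \ref{inj} proves the injectivity of $\Phi$ and Corollary \ref{unique}, by an argument in the spirit of Nelson's analytic vectors \cite{N}. Section \ref{long} contains the proof of Corollary \ref{longtime}.

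\section{Preliminaries}\label{prelim}

\subsection{The finite rank case}
The set $\cM(N)$ of $u$ such that $H_u$ has rank $N$ is a complex submanifold of $L^2_+$ made of rational functions. We endow it with the symplectic form $4\,{\rm Im}(\cdot|\cdot)$. Given $a_1>b_1>\dots>a_N>b_N>0$, we define $F$ and positive numbers $\rho_j,\kappa_k$ by
\begin{equation}\label{F1}
F(z)=\prod_{j=1}^N\frac{z-b_j}{z-a_j}=1+\sum_j\frac{\rho_j}{z-a_j},\qquad \frac1{F(z)}=1-\sum_k\frac{\kappa_k}{z-b_k}.
\end{equation}
We use the following results of \cite[Theorem 1.1, Corollary 1, and \S\S3.1, 3.2, 3.6]{GG2}.

\begin{proposition}[G\'erard--Grellier]\label{GG}
There is a diffeomorphism $(a,b,\varphi,\theta)\mapsto u$, from the set of such sequences times $\T^{2N}$ onto an open subset of $\cM(N)$, with the following properties.
\begin{enumerate}
\item[(a)] The $a_j$ and the $b_k$ are the eigenvalues of $H_u^2$ and $K_u^2$ on $\Ran H_u$. The projections $u_j$ and $u'_k$ of $u$ on the corresponding eigenlines satisfy $\|u_j\|^2=\rho_j$, $\|u'_k\|^2=\kappa_k$ and
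$$H_uu_j=\sqrt{a_j}\,e^{i\varphi_j}u_j,\qquad K_uu'_k=\sqrt{b_k}\,e^{-i\theta_k}u'_k,$$
$$u_j=\rho_j\sum_k\frac{u'_k}{a_j-b_k},\qquad u'_k=\kappa_k\sum_j\frac{u_j}{a_j-b_k}.$$
\item[(b)] The symplectic form is $2\sum_j(da_j\wedge d\varphi_j+db_j\wedge d\theta_j)$.
\item[(c)] We have $Q=\sum(a_j-b_j)$ and $\|u\|_{L^4}^4=\sum(a_j^2-b_j^2)$. Equation (\ref{szego}) reads $\dot a_j=\dot b_j=0$, $\dot\varphi_j=a_j$, $\dot\theta_j=-b_j$.
\end{enumerate}
\end{proposition}

For $\omega\in\Omega$, let $u^N(\omega)\in\cM(N)$ be the function with angles $(\varphi_j,\theta_j)_{j\le N}$ and eigenvalues
$$a_j=\alpha_j-\alpha_{N+1}=\sum_{i=j}^N(p_i+q_i),\qquad b_j=\beta_j-\alpha_{N+1}=a_j-p_j .$$
Since $\cN(u^N)=\sum_{j\le N}j(p_j+q_j)$, property (b) shows that the law of $u^N$ is proportional to $e^{-\cN}$ times the symplectic volume. Also $Q(u^N)=Q_N$, and computing residues in (\ref{F1}) gives
$$r_j^N=\rho_j/\sqrt{a_j},\qquad w_k^N=\kappa_k\sqrt{b_k}.$$

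Write $u_j=H_u(a_j^{-1/2}e^{i\varphi_j}u_j)$. By (a) and the symmetry $(H_uh|h')=(H_uh'|h)$,
$$(u_j|1)=r^N_je^{-i\varphi_j},\qquad T_z^*u_j=r_j^Ne^{-i\varphi_j}\sum_{k,l}\frac{w^N_ke^{-i\theta_k}\,u_l}{(a_j-b_k)(a_l-b_k)} .$$
Let $A_N(c)$ be given by (\ref{Ac}) with $r^N,w^N$ in place of $r,w$, and $A_N(c)=0$ if $m(c)>N$. By iteration, summing over chains of length $n$,
\begin{equation}\label{chain}
\hat u_j(n)=\sum_{c:\,j_0=j}A_N(c)e^{-i\psi(c)},\qquad \hat u^N(n)=\sum_cA_N(c)e^{-i\psi(c)}.
\end{equation}
This is the inverse spectral formula of \cite{GG2}. It shows that the maps $u\mapsto e^{i\eta}u(e^{i\eta'}z)$ translate the angles, so they preserve the law of $u^N$. A given character $e^{-i\psi}$ comes from at most $(n+1)!\,n!$ chains. Hence, if $\E'$ denotes the integral over the angles,
\begin{equation}\label{bessel}
\E'\Big|\sum_cx(c)e^{-i\psi(c)}\Big|^2\le (n+1)!\,n!\sum_c|x(c)|^2 .
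\end{equation}

We shall also need the expansions
\begin{equation}\label{F2}
\frac{F(z)}z=\frac{F(0)}z+\sum_j\frac{\rho_j/a_j}{z-a_j},\qquad \frac z{F(z)}=z-Q-\sum_k\frac{\kappa_kb_k}{z-b_k},
\end{equation}
where $F(0)>0$, and the matrices
$$W_{jk}=\frac{\rho_j\kappa_k}{(a_j-b_k)^2},\qquad \tilde W_{jk}=\frac{b_k}{a_j}W_{jk},\qquad D_{jk}=\frac{r^N_jw^N_k}{(a_j-b_k)^2}.$$
Differentiate each of the four expansions in (\ref{F1}), (\ref{F2}) at the $a_j$ or the $b_k$, whichever are its zeros. This shows that all row sums and column sums of $W$ and $\tilde W$ are at most $1$. The same holds for $D_{jk}=(W_{jk}\tilde W_{jk})^{1/2}$ by the Cauchy--Schwarz inequality. Notice that
\begin{equation}\label{Asquare}
A_N(c)^2=r^N_{j_0}\Big(\prod_{l=1}^nD_{j_{l-1}k_l}D_{j_lk_l}\Big)r^N_{j_n}.
\end{equation}

\subsection{The random spectrum}
Set
$$\Lambda=1+\sup_{1\le j\le N<\infty}j^{1/3}\Big(\Big|\sum_{i=j}^N\Big(p_i-\frac1i\Big)\Big|+\Big|\sum_{i=j}^N\Big(q_i-\frac1i\Big)\Big|\Big).$$
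For $|x|\le i/2$ we have $\E e^{x(p_i-1/i)}\le e^{x^2/i^2}$. Doob's inequality with $x=\pm\sqrt j/2$ gives
$$\P\Big(\sup_N\Big|\sum_{i=j}^N(p_i-1/i)\Big|>sj^{-1/3}\Big)\le Ce^{-sj^{1/6}/2}.$$
Summing over $j$, we obtain
\begin{equation}\label{tail}
\P(\Lambda>s)\le Ce^{-cs}.
\end{equation}
Throughout the paper, $C_\Lambda$ denotes a quantity of the form $Ce^{C\Lambda}$, where $C$ may depend on a fixed Fourier index but not on $N$. By definition of $\Lambda$,
\begin{equation}\label{position}
|\alpha_j+2\log j|+|\beta_j+2\log j|\le C\Lambda .
\end{equation}
The vector $(\alpha_j,\beta_j)_{j\le J}$ is an invertible linear function of $\alpha_1,p_1,q_1,\dots,q_{J-1},p_J$, and $\alpha_1-q_J$ does not depend on $q_J$. So this vector has a density, and the frequencies are almost surely rationally independent. By Kronecker's theorem, $\mathcal T_t$ is then ergodic on the torus of angles.

\subsection{The Liouville operator}\label{secL}
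We use standard facts on Wick products and hypercontractivity \cite{J}. Estimates of the following kind are familiar for singular stochastic equations, see for instance \cite{GuP}. In this subsection, norms are taken in $L^2(\gamma)$, and $E_M$ is the conditional expectation given $P_Mu$. With $\tilde Q=\sum_n(|g_n|^2-1)/n$, we have
\begin{equation}\label{Rwick}
R_{n-1}=\sum_{n_1+n_2=n+n_3}\frac{:\!g_{n_1}g_{n_2}\bar g_{n_3}\!:}{\sqrt{n_1n_2n_3}}-2\tilde Q\,\frac{g_n}{\sqrt n}.
\end{equation}
Indeed, for $M\ge n$, restricting all indices to $[1,M]$ gives $R_{n-1}(P_Mu)$. The convolution powers of $f(n)=(1+|n|)^{-1}$ on $\Z$ satisfy
\begin{equation}\label{convol}
f^{*l}(x)\le C\,\frac{\log^{l-1}(2+|x|)}{1+|x|},\qquad l=1,2,3.
\end{equation}
Therefore (\ref{Rwick}) converges, and $\|R_n\|^2\le C\log^2(n+2)/(n+1)$.

Let $\partial_n,\bar\partial_n$ be the derivatives with respect to $\hat u(n)$ and its conjugate. For a polynomial $G$ in finitely many of these variables, set
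$$\cL G=-i\sum_n\big(R_n\,\partial_nG-\bar R_n\,\bar\partial_nG\big).$$

\begin{lemma}\label{Lbound}
Let $G$ be a polynomial of degree at most $d$ in the first $M\ge2$ modes. Then
$$\|\cL G\|\le C_d\log M\,\|G\|,\qquad \|(1-E_{M'})\cL G\|\le C_d\,M'^{-1/5}\|G\|\quad\text{if }M'\ge6M^2 .$$
\end{lemma}

\begin{proof}
The last term of (\ref{Rwick}) contributes $2i\tilde Q\sum_n(g_n\partial_{g_n}-\bar g_n\partial_{\bar g_n})G$. The sum has norm at most $d\|G\|$, and $\|(1-E_{M'})\tilde Q\|\le M'^{-1/2}$. So both bounds hold for this term, by hypercontractivity.

For the other term, let $\mathsf A_n=\partial_{g_n}$ and $\mathsf B_n=\partial_{\bar g_n}$ be the annihilation operators, so that $g_n=\mathsf A_n^*+\mathsf B_n$ and $\bar g_n=\mathsf B_n^*+\mathsf A_n$. The operator to be estimated is
$$-\frac i2\sum_nn\Big(\frac{\partial V}{\partial\bar g_n}\mathsf A_n-\frac{\partial V}{\partial g_n}\mathsf B_n\Big),\qquad V=\sum_{n_1+n_2=n_3+n_4}\frac{:\!g_{n_1}g_{n_2}\bar g_{n_3}\bar g_{n_4}\!:}{\sqrt{n_1n_2n_3n_4}}.$$
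Expand it in normally ordered monomials. Let $I\subset\{1,2,3,4\}$ be the set of positions carrying annihilation operators, and $\epsilon=(-1,-1,1,1)$. The coefficient of the monomial is
$$-\frac i2\,\frac{x}{\sqrt{n_1n_2n_3n_4}},\qquad x=\sum_{l\in I}\epsilon_ln_l=-\sum_{l\notin I}\epsilon_ln_l .$$
It vanishes unless $1\le|I|\le3$.

Fix $I$. On chaoses of order at most $d$, the corresponding operator has norm at most $C_d$ times the norm of this kernel, seen as a matrix from the annihilated indices to the created ones. This matrix is a direct sum over $x$ of blocks of rank one. Only $|x|\le3M$ acts on $G$. By (\ref{convol}), the square of the norm of a block is at most
$$Cx^2f^{*|I|}(x)f^{*(4-|I|)}(x)\le C\log^2(2+|x|).$$
This proves the first bound.

Applying $1-E_{M'}$ keeps only the terms where some created index exceeds $M'$. As $|x|\le M'/2$, the factor $f^{*(4-|I|)}(x)$ is then replaced by $C\sum_{n>M'}n^{-2}\log n$. The square of the norm of a block becomes at most $CM\log^3M'/M'\le CM'^{-2/5}$.
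\end{proof}

Let $\mathcal D$ be the space of those $G$ in a finite sum of chaoses such that $\|G-E_MG\|=O((\log M)^{-B})$ for every $B$. Decompose such a $G$ into the pieces $(E_{2^j}-E_{2^{j-1}})G$. The first bound of the lemma shows that $\cL G:=\lim_j\cL E_{2^j}G$ exists in $L^2(\gamma)$. Now use the second bound for the pieces with $6\cdot4^j\le M'$, and the first one for the others. We obtain
\begin{equation}\label{LD}
\cL\,\mathcal D\subset\mathcal D .
\end{equation}

\section{The limit of the inverse spectral formula}\label{conv}

\subsection{Estimates on the normalization constants}
The intervals $(b_j,a_j)$ fill about one half of $[0,a_1]$. This determines the size of $F$. For $0\le s\le a_1$, set
$$\delta(s)=\min\big(1,e^{\Lambda-(a_1-s)/6}\big).$$

\begin{lemma}\label{Fbound}
Assume that $z=s+i\eta$ with $0\le s\le a_1$ and $\delta(s)\le\eta\le1$, or that $z$ is real and $z\ge a_1+1$. Then $|z-a_1|\ge1$ and
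$$C_\Lambda^{-1}\le|F(z)|\,\Big|\frac{z-a_1}z\Big|^{1/2}\le C_\Lambda .$$
\end{lemma}

\begin{proof}
The first claim holds because $\delta(s)=1$ for $a_1-s\le1$. Let $\xi$ be the indicator function of $\bigcup_j(b_j,a_j)$, and $\Xi(x)=\int_0^x(\xi-\frac12)$. If $x\in[a_{j+1},a_j]$, with $a_{N+1}=0$, then
$$|\Xi(x)|\le\frac12\Big|\sum_{i=j+1}^N(p_i-q_i)\Big|+\frac{p_j+q_j}2\le2\Lambda j^{-1/3}\le2\Lambda\delta(x).$$
In the last step we used $a_1-x\le2\log j+2+\Lambda$. Next, integrating by parts,
$$\log F(z)=\int_0^{a_1}\frac{\xi(x)\,dx}{z-x}=\frac12\log\frac z{z-a_1}+\frac{\Xi(a_1)}{z-a_1}-\int_0^{a_1}\frac{\Xi(x)\,dx}{(z-x)^2}.$$
The boundary term and the integral over $|x-{\rm Re}\,z|\ge1$ are $O(\Lambda)$. On the remaining region $|\Xi(x)|\le C\Lambda\eta$, so this part is $O(\Lambda)$ too.
\end{proof}

Let $z=s+i\eta$ and $I=[s-\eta,s+\eta]$. Taking imaginary parts in (\ref{F1}) and (\ref{F2}), we obtain
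\begin{equation}\label{window}
\begin{aligned}
\sum_{a_j\in I}\rho_j&\le2\eta|F(z)|,& F(0)\mathbf 1_{0\in I}+\sum_{a_j\in I}\frac{\rho_j}{a_j}&\le2\eta\Big|\frac{F(z)}z\Big|,\\
\sum_{b_k\in I}\kappa_k&\le\frac{2\eta}{|F(z)|},&\sum_{b_k\in I}\kappa_kb_k&\le2\eta\Big|\frac z{F(z)}\Big| .
\end{aligned}
\end{equation}

\begin{lemma}\label{weighted}
For every integer $l\ge0$ and every length $n$,
\begin{equation}\label{mass}
\sum_{l\le\alpha_1-\alpha_j<l+1}r^N_j\le\frac{C_\Lambda}{\sqrt{1+l}},\qquad\sum_{c\text{ of length }n}m(c)^{1/4}A_N(c)^2\le C_\Lambda .
\end{equation}
\end{lemma}

\begin{proof}
Apply the Cauchy--Schwarz inequality to each line of (\ref{window}), and use Lemma \ref{Fbound}. For $\delta(s)\le\eta\le1$, this gives
$$\sum_{a_j\in I}r_j^N\le C_\Lambda\eta|z-a_1|^{-1/2},\qquad\sum_{b_k\in I}w_k^N\le C_\Lambda\eta|z-a_1|^{1/2}.$$
The choice $\eta=1$ gives the first estimate, and the bound $C_\Lambda\sqrt{1+l}$ for the analogous sum of the $w_k^N$. The choice $\eta=\delta(s)$ shows that each term of these two sums is at most $C_\Lambda e^{-l/6}\sqrt{1+l}$. By (\ref{position}), their indices are at most $C_\Lambda e^{l/2}$. Since $\frac18<\frac16$, the vectors $r^N$ and $w^N$ have norm at most $C_\Lambda$ in the space $\mathcal X$ defined by
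$$\|x\|_{\mathcal X}^2=\sum_jj^{1/4}|x_j|^2 .$$

We claim that $D$ and $D^T$ have norm at most $C_\Lambda$ on $\mathcal X$. The entries with $|a_j-b_k|\le1$ satisfy $C_\Lambda^{-1}\le j/k\le C_\Lambda$, and Schur's test applies to them. The other entries are bounded by $r^N_jw^N_k$, which is a matrix of rank one with factors in $\mathcal X$.

Finally, bound $m(c)^{1/4}$ by the sum of the powers $1/4$ of the $2n+1$ entries of $c$. By (\ref{Asquare}), each resulting sum is the inner product in $\mathcal X$ of two vectors obtained from $r^N$ by applying $D^T$ and $D$ alternately.
\end{proof}

\subsection{Convergence}

\begin{proposition}\label{convergence}
Statement (i) of Theorem \ref{main} holds, and $\hat u^N(n)\to\Phi_n$ in probability. With $\tau_n=1/(16(2n+1))$, we have
\begin{equation}\label{analytic}
\sum_{c\text{ of length }n}e^{2\tau_n|\sigma(c)|}A(c)^2\le C_\Lambda .
\end{equation}
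Almost surely, the partial sums over $m(c)\le M$ of
\begin{equation}\label{series}
\Phi_n(\mathcal T_t\omega)=\sum_cA(c)e^{-i\psi(c)}e^{-it\sigma(c)}
\end{equation}
converge locally uniformly in the strip $|{\rm Im}\,t|<\tau_n$.
\end{proposition}

\begin{proof}
Fix $j$ and put $s_N=\alpha_j-\alpha_N$ for $N>j$. By (\ref{rw}),
$$\log\frac{r_j^N}{r_j^{N-1}}=\log\frac{s_N+p_N}{\sqrt{s_N(s_N+p_N+q_N)}}=\frac{p_N-q_N}{2s_N}+O\Big(\frac{p_N^2+q_N^2}{s_N^2}\Big).$$
Almost surely, $\sum(p_N-q_N)$ and $\sum(p_N^2+q_N^2)$ converge, and $s_N$ increases. By Abel's criterion, $r_j^N$ has a positive limit. For $w_k^N$ the ratio is the inverse of the above, with $s_N=\beta_k-\alpha_N$.

Thus $A_N(c)\to A(c)$ for every $c$, and (\ref{mass}) also holds for $r$ and $A$. The weight $m(c)^{1/4}$ then gives $\sum_c|A_N(c)-A(c)|^2\to0$. By (\ref{chain}) and (\ref{bessel}), for almost all actions $\hat u^N(n)$ converges in $L^2$ of the angles to the series in (\ref{Phi}).

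Estimate (\ref{analytic}) follows from $|\sigma(c)|\le(2n+1)(2\log m(c)+C\Lambda)$. For fixed actions, the partial sums of (\ref{series}) form a martingale in $M$. By (\ref{bessel}) and (\ref{analytic}), it is bounded in $L^2$ with values in the Bergman space of any bounded rectangle in the strip. Therefore it converges almost surely in that space.
\end{proof}

\subsection{The range of the Hankel operator}
The next lemma says that $\cM(N)$ is asymptotically tangent to every fixed Fourier mode.

\begin{lemma}\label{range}
For every $n\ge0$ there is $c>0$ such that $\E\,{\rm dist}(z^n,\Ran H_{u^N})^2=O(N^{-c})$.
\end{lemma}

\begin{proof}
Write $u=u^N$. By Beurling's theorem, $\ker H_u=\Theta L^2_+$ for an inner function $\Theta$. The square of the distance is $\sum_{m\le n}|\hat\Theta(m)|^2$. In particular $|\Theta(0)|^2=1-\sum_j\rho_j/a_j=F(0)$.

The function $T_z^*\Theta$ belongs to $\Ran H_u$, and $H_u\Theta=0$ reads $K_uT_z^*\Theta=-\overline{\Theta(0)}u$. Hence
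$$T_z^*\Theta=-\Theta(0)\sum_kb_k^{-1/2}e^{-i\theta_k}u'_k .$$
Taking norms, we see that the numbers $\pi_k=F(0)\kappa_k/b_k$ have sum at most $1$. Now express the $u'_k$ in terms of the $u_j$, and use (\ref{chain}), (\ref{Asquare}) and the argument of (\ref{bessel}). With $y_j=\rho_j/a_j$, we get
\begin{equation}\label{Theta}
\E'|\hat\Theta(m+1)|^2\le C_m\sum_k\pi_k\big(W^T(\tilde WW^T)^my\big)_k .
\end{equation}
Here we used that $a_j^{-1/2}((DD^T)^mr^N)_j=((\tilde WW^T)^my)_j$.

Say that $\rho_j$ and $y_j$ are located at $a_j$, that $\kappa_k$ and $\kappa_kb_k$ are located at $b_k$, and that $F(0)$ is located at $0$. By (\ref{window}) with $\eta=\delta(s)$, any of these numbers located at $s$ is at most $C_\Lambda(1+a_1)\delta(s)^{1/2}$. Moreover $a_1=2\log N+O(\Lambda)$, so $\delta(s)\le C_\Lambda N^{-1/3}$ for $s\le2n+2$. Consequently, the following quantities are bounded by $\e=C_\Lambda N^{-1/7}$:
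\begin{itemize}
\item $F(0)(1+a_1)$, and the $y_j$ with $a_j\le2n+2$;
\item the entries $W_{jk}$, $\tilde W_{jk}$ with $|a_j-b_k|>1$ and $\min(a_j,b_k)\le2n+2$.
\end{itemize}

Let $s\le2n+1$, and let $x$ be a nonnegative vector of sum at most $1$ whose entries located in $[0,s+1]$ are at most $\e'$. Then $W^Tx$, or $\tilde Wx$, has sum at most $1$, and its entries located in $[0,s]$ are at most $\e'+\e$. Starting from $y$, we infer that for $m<n$ the terms of (\ref{Theta}) with $b_k\le1$ contribute $O(\e)$. The other terms contribute at most $C\sum_{b_k>1}\pi_k\le CF(0)Q\le C\e$.

We have proved that $\E'\,{\rm dist}^2\le C_\Lambda N^{-1/7}$. We use this bound when $\Lambda\le c'\log N$ with $c'$ small. Otherwise we use (\ref{tail}) and the fact that the distance is at most $1$.
\end{proof}

\section{The law of the limit}\label{law}

\subsection{Integration by parts}
Let $\mathcal P$ be the algebra generated by $\|u\|_{L^4}^4$, by the Fourier coefficients of $u$, $|u|^2$ and $|u|^2u$, and by their conjugates. It contains $Q$ and $\cE$, and is stable under $\partial_n$ and $\bar\partial_n$. By H\"older's inequality, every $G\in\mathcal P$ satisfies, for some $d$,
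\begin{equation}\label{Gbound}
|G(u)|\le C(1+\|u\|_{L^6})^d,\qquad|dG(u)\cdot h|\le C(1+\|u\|_{L^6})^d\|h\|_{L^2}.
\end{equation}
The theorems of Nehari and M.~Riesz give $\|u\|_{L^6}\le C\|H_u\|$, see \cite{P}. For $u=u^N$ we have $\|H_u\|^2=a_1$, each moment of which is bounded by a power of $\log N$.

\begin{proposition}\label{ibp}
For $G\in\mathcal P$ and $n\ge0$, there is $c>0$ such that
$$\E\big[\bar\partial_nG(u^N)-(n+1)\hat u^N(n)G(u^N)\big]=O(N^{-c}).$$
\end{proposition}

\begin{proof}
Let $e=z^n$ or $e=iz^n$, and $\ell(u)=4\,{\rm Im}(u|e)$. The tangent space to $\cM(N)$ at $u$ is a complex subspace. Hence the Hamiltonian vector field $X$ of $\ell$ on $\cM(N)$ is the orthogonal projection of $e$ on this space.

The tangent space contains $\Ran H_u$. Indeed, if $v\in\Ran H_u$, then $\Ran H_{u+\e v}\subset\Ran H_u$, with equality for small $\e$. It also contains $\sum_m(m+1)\hat u(m)z^m$, because $\cM(N)$ is invariant under $u\mapsto e^{i\eta}u(e^{i\eta}z)$. Therefore
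\begin{equation}\label{X}
\|X-e\|_{L^2}\le{\rm dist}(z^n,\Ran H_u),\qquad X\cN=2(n+1)\,{\rm Re}(u|e).
\end{equation}

We claim that
\begin{equation}\label{kms}
\E[XG]=\E[G\,X\cN].
\end{equation}
Since $X$ preserves the volume, the integral of $X(\chi Ge^{-\cN})$ vanishes whenever $\chi$ is smooth and compactly supported in the domain of the coordinates. We take
$$\chi=\chi_0(\e\cN)\prod_{j\le N}\chi_1(p_j/\e)\chi_1(q_j/\e),$$
where $\chi_0$ is a cutoff equal to $1$ near $0$, and $\chi_1=1-\chi_0$. We must show that the terms containing a derivative of $\chi$ tend to $0$ with $\e$. This is clear for $\chi_0$. By Proposition \ref{GG}(b),
$$Xp_j=\tfrac12(\partial_{\theta_j}-\partial_{\varphi_j})\ell,\qquad Xq_j=\tfrac12(\partial_{\varphi_{j+1}}-\partial_{\theta_j})\ell,$$
with no term $\partial_{\varphi_{N+1}}$. These functions are $O(\cN^{1/2})$, since $\ell$ is a trigonometric polynomial of bounded degree in the angles and $|\ell|\le4\cN^{1/2}$. By dominated convergence, it suffices to check that $Xp_j\to0$ as $p_j\to0$, the other variables being fixed, and similarly for $q_j$.

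As $p_j\to0$, the numbers $r^N_j$ and $w^N_j$ tend to $0$ and the others stay bounded. So $D_{jk}\to0$ and $D_{kj}\to0$ for $k\ne j$. By (\ref{Asquare}) and $D_{jj}\le1$, we get $A_N(c)\to0$ for every chain containing $j$. This proves that $Xp_j\to0$. For $q_j$ with $j<N$, the same argument applies to the pair $r^N_{j+1},w^N_j$. As $q_N\to0$, we have $w_N^N\to0$, and all the entries $D_{jN}$ tend to $0$. This proves (\ref{kms}).

By (\ref{Gbound}), (\ref{X}) and Lemma \ref{range}, replacing $XG$ by $dG\cdot e$ in (\ref{kms}) produces an error $O(N^{-c})$. It remains to combine the two choices of $e$.
\end{proof}

Put $\delta_n=(n+1)\hat u(n)-\bar\partial_n$, and let $\bar\delta_n$ be the conjugate operator. For multi-indices $\mathbf k,\mathbf l$, the polynomials $\Psi_{\mathbf k\mathbf l}=\delta^{\mathbf k}\bar\delta^{\mathbf l}1$ are the Hermite polynomials of $\gamma$. Iterating Proposition \ref{ibp} and its conjugate, we obtain
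\begin{equation}\label{hermite}
\E[(G\Psi_{\mathbf k\mathbf l})(u^N)]=\E[\bar\partial^{\mathbf k}\partial^{\mathbf l}G(u^N)]+O(N^{-c}),\qquad G\in\mathcal P .
\end{equation}
For $G=1$, this shows that all joint moments of the $\hat u^N(n)$ converge to those of $\gamma$. Combined with Proposition \ref{convergence}, this gives the first half of Theorem \ref{main}(ii).

\begin{corollary}\label{gauss}
We have $\hat u^N(n)\to\Phi_n$ in every $L^p(\Omega)$, $p<\infty$, and the law of $\Phi$ is $\gamma$.
\end{corollary}

\subsection{The trace formulae}
From now on, $u=\Phi(\omega)$. A priori, the energy of $u^N$ could retain some randomness from frequencies escaping to infinity. We exclude this by computing a variance in two ways.

\begin{proof}[Proof of Theorem \ref{trace}]
By Proposition \ref{GG}(c),
$$\cE(u^N)=2\sum_{i\le j\le N}p_iq_j-Q_N^2=\sum_{j\le N}d_j,\qquad d_j=2Q_{j-1}(q_j-p_j)+2p_jq_j-p_j^2 .$$
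The $d_j$ are martingale differences, and $\|d_j\|_{L^p}\le C_p(1+\log j)/j$. By Burkholder's inequality, $\cE(u^N)$ converges in every $L^p$ to a centered variable $Y$.

Set $h_j=\sum_{i\le j}i^{-1}$ and $h'_j=\sum_{i\le j}i^{-2}$. From $\E p_j^k=\E q_j^k=k!/j^k$ we get
$$\E d_j^2=\frac{8(h_{j-1}^2+h'_{j-1})}{j^2}+\frac{16h_{j-1}}{j^3}+\frac{16}{j^4}=\frac{8(h_j^2+h'_j)}{j^2}.$$
We recall the Euler sums \cite{BB}
$$\sum_{j\ge1}\frac{h_j^2}{j^2}=\frac{17}4\zeta(4),\qquad\sum_{j\ge1}\frac{h_{j-1}^2}{j^2}=\frac{11}4\zeta(4).$$
Also $\zeta(2)^2=\frac52\zeta(4)$, so that $\sum h'_j/j^2=\frac12(\zeta(2)^2+\zeta(4))=\frac74\zeta(4)$. Hence
\begin{equation}\label{varY}
\E Y^2=48\,\zeta(4).
\end{equation}

Next we compute $\E[Y|P_Mu]$. Apply (\ref{hermite}) to $G=\cE-\cE\circ P_M$ and to a nonconstant Hermite polynomial in the first $M$ modes. The derivatives of $G$ of order at least $4$ in these modes vanish. So does $\partial_n\bar\partial_nG$, because $\partial_n\bar\partial_n\cE=-4|\hat u(n)|^2$. Every other derivative of order $1$, $2$ or $3$ is multiplied by a nontrivial character under $u\mapsto e^{i\eta}u(e^{i\eta'}z)$, so its expectation is zero. Letting $N\to\infty$, we conclude that
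\begin{equation}\label{condY}
\E[Y|P_Mu]=\cE(P_Mu)-\E\,\cE(P_Mu).
\end{equation}

On the other hand, with all indices in $[1,M]$,
$$\cE(P_Mu)=\sum_{\substack{n_1+n_2=n_3+n_4\\ n_1\ne n_3,\,n_4}}\frac{g_{n_1}g_{n_2}\bar g_{n_3}\bar g_{n_4}}{\sqrt{n_1n_2n_3n_4}}-\sum_n\frac{|g_n|^4}{n^2}.$$
The mean of this variable tends to $-2\zeta(2)=-\pi^2/3$. The two sums are uncorrelated. The variance of the second one tends to $20\zeta(4)$. The variance of the first one is $4\sum(n_1n_2n_3n_4)^{-1}$, over the same indices, and tends to
$$4\Big(\sum_{m\ge2}\Big(\frac{2h_{m-1}}m\Big)^2-2\zeta(2)^2+\zeta(4)\Big)=28\,\zeta(4).$$
The total is $48\zeta(4)$. By (\ref{varY}) and (\ref{condY}), the martingale $\E[Y|P_Mu]$ converges to $Y$ in $L^2$, hence almost surely and in every $L^p$. This is the second formula.

For the first one, $Q(u^N)-h_N$ converges to $Z=\sum(p_j-1/j)$. Apply (\ref{hermite}) to $G=Q-Q\circ P_M$ and to $G=1$, noting that $h_NN^{-c}\to0$. We get $\E[Z|P_Mu]=Q(P_Mu)-h_M$. The variance of this variable tends to $\zeta(2)=\E Z^2$, and we conclude as before.
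\end{proof}

\subsection{The equation}

\begin{proof}[Proof of Theorem \ref{main}(iii)]
We first show that
\begin{equation}\label{Rconv}
R_n(u^N)\to R_n(u)\quad\text{in }L^2(\Omega).
\end{equation}
For $M>n$, consider the real valued function $G=\cE-\cE\circ P_M+\int\cE\circ P_M\,d\gamma$. It satisfies
$$\bar\partial_nG=2(R_n-R_n\circ P_M),\qquad\partial_n\bar\partial_n(G^2)=2|\bar\partial_nG|^2 .$$
Moreover, $G(u^N)\to Y-\E[Y|P_Mu]$ in $L^4$. Applying (\ref{hermite}) to $G^2$ and to $\delta_n\bar\delta_n1$, we obtain
$$\limsup_{N\to\infty}\E|R_n(u^N)-R_n(P_Mu^N)|^2\le C_n\|Y-\E[Y|P_Mu]\|_{L^4}^2 .$$
The right hand side tends to $0$ as $M\to\infty$. Since $R_n(P_Mu^N)\to R_n(P_Mu)$ by Corollary \ref{gauss}, (\ref{Rconv}) follows.

Now let $\e_N=\sum_{i>N}(q_i-p_i)$, so that $\alpha_j=a_j-2Q_N+\e_N$ and $\beta_j=b_j-2Q_N+\e_N$. By Proposition \ref{GG}(c) and (\ref{chain}), the function $v(t)=u^N(\mathcal T_t\omega)$ solves
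$$i\partial_tv=R(v)+\e_Nv .$$
Since $\mathcal T_t$ preserves $\P$ and $\e_N\to0$ in $L^2$, we can pass to the limit in the integral form of this equation. This gives (\ref{integral}) for $\Phi(\mathcal T_t\omega)$, first for fixed $t$ and then for all $t$ by continuity. The coefficients are analytic by Proposition \ref{convergence}. Finally, the bound on $\|R_n\|$ after (\ref{convol}) shows that $\partial_tu\in L^2_{\rm loc}(\R,H^{-s})$ almost surely, for every $s>0$.
\end{proof}

\section{The injectivity of $\Phi$}\label{inj}

\subsection{Time derivatives}
Let $v$ be an admissible solution, so that $\E|G(v(t))|\le C\|G\|_{L^2(\gamma)}$ for every $G$. If $G$ is a polynomial, the chain rule gives
$$G(v(t))-G(v(s))=\int_s^t\cL G(v(t'))\,dt' .$$
By approximation, this identity holds in $L^1$ for every $G\in\mathcal D$. In view of (\ref{LD}), the map $t\mapsto\hat v(t,n)$ is smooth with values in $L^1$, and
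\begin{equation}\label{deriv}
\partial_t^l\hat v(t,n)=G_{n,l}(v(t)),\qquad G_{n,l}:=\cL^l\hat u(n).
\end{equation}
This applies to $v(t)=\Phi(\mathcal T_t\omega)$, whose derivatives also exist pathwise. We fix Borel representatives of the $G_{n,l}$. Then, almost surely,
\begin{equation}\label{taylor}
\partial_t^l\,\Phi_n(\mathcal T_t\omega)\big|_{t=0}=G_{n,l}(\Phi(\omega))\qquad\text{for all }n,l .
\end{equation}

\subsection{Recovering the actions and the angles}

\begin{proof}[End of the proof of Theorem \ref{main}]
Let $S_{n,M}$ be the partial sum in (\ref{Phi}). By Birkhoff's theorem on the torus of angles, almost surely
\begin{equation}\label{besicovitch}
\lim_{T\to\infty}\frac1{2T}\int_{-T}^T|(\Phi_n-S_{n,M})(\mathcal T_t\omega)|^2dt=\E'|\Phi_n-S_{n,M}|^2
\end{equation}
for all $n$ and $M$, and the right hand side tends to $0$ as $M\to\infty$. Hence $\Phi_n(\mathcal T_t\omega)$ is almost periodic in the sense of Besicovitch, and (\ref{series}) is its Fourier series.

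Let $\Omega_0$ be a Borel set of full measure on which this property, identity (\ref{taylor}), the conclusions of Proposition \ref{convergence} and the rational independence of the frequencies all hold. We show that $\omega\in\Omega_0$ is determined by $\Phi(\omega)$.

By (\ref{taylor}) and analyticity, $\Phi(\omega)$ determines the functions $t\mapsto\Phi_n(\mathcal T_t\omega)$, and thus their Fourier series. For $n=0$ the series is
$$\sum_jr_je^{-i\varphi_j}e^{-it\alpha_j},\qquad r_j>0 .$$
It determines the decreasing sequence $(\alpha_j)$ and the angles $\varphi_j$.

For $n=1$, the frequencies $\sigma(c)$ are the numbers $\alpha_j+\alpha_l-\beta_k$, and all of them occur with a nonzero coefficient. By rational independence, the $\beta_k$ are exactly the numbers $x$ such that $2\alpha_1-x$ and $2\alpha_2-x$ are both frequencies. The coefficient at $2\alpha_1-\beta_k$ is a positive multiple of $e^{-i(2\varphi_1+\theta_k)}$, which determines $\theta_k$. Finally $p_j=\alpha_j-\beta_j$ and $q_j=\beta_j-\alpha_{j+1}$.

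Thus $\Phi$ is one to one on $\Omega_0$. Its inverse is Borel by the Lusin--Souslin theorem.
\end{proof}

\subsection{Admissible solutions}

\begin{proof}[Proof of Corollary \ref{unique}]
Fix $n$. By (\ref{taylor}), (\ref{bessel}) and (\ref{analytic}),
$$\E'|G_{n,l}\circ\Phi|^2\le C_\Lambda\,(l!\,\tau_n^{-l})^2 .$$
The constant $C_\Lambda$ need not be integrable. However, $G_{n,l}$ belongs to the sum of the chaoses of order at most $2l+1$, so $\|G_{n,l}\|_{L^4}\le C^{l+1}\|G_{n,l}\|_{L^2}$ by hypercontractivity. Splitting according to whether $\Lambda\le s$ or not, we get
$$\|G_{n,l}\|_{L^2}^2\le Ce^{Cs}(l!\,\tau_n^{-l})^2+C^{2l+2}\,\P(\Lambda>s)^{1/2}\|G_{n,l}\|_{L^2}^2 .$$
Take $s=C'(l+1)$ with $C'$ large. By (\ref{tail}), the last term is absorbed, and
$$\|G_{n,l}\|_{L^2(\gamma)}\le C_n^{l+1}\,l!\,.$$
In view of (\ref{deriv}), for any admissible solution the map $t\mapsto\hat v(t,n)\in L^1$ is real analytic on $\R$, and its Taylor series at $0$ depends only on $v(0)$. By Theorem \ref{main}, $\Phi(\mathcal T_t\Phi^{-1}(v(0)))$ is an admissible solution with the same initial value. The two solutions therefore coincide.
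\end{proof}

\section{Long time behaviour}\label{long}

\begin{proof}[Proof of Corollary \ref{longtime}]
The ergodic decomposition follows from Theorem \ref{main} and Kronecker's theorem. Almost periodicity was proved in (\ref{besicovitch}). We now fix the actions and study
$$f(t)=\hat u(t,0)=\sum_jr_je^{-i\varphi_j}e^{-it\alpha_j}.$$

We first claim that $\sum r_j=\infty$. For $x\ge1$, Lemma \ref{Fbound} and the inequality $\rho_j\le\sqrt{a_1}\,r_j^N$ give
$$\frac{C_\Lambda^{-1}}{\sqrt x}\le\frac{F(a_1+x)}{\sqrt{a_1}}\le\frac1{\sqrt{a_1}}+\sum_{j\le N}\frac{r_j^N}{x+\alpha_1-\alpha_j}.$$
By (\ref{mass}), the tails of the last sum are small uniformly in $N$. Letting $N\to\infty$, we obtain $\sum r_j\ge C_\Lambda^{-1}\sqrt x$ for every $x\ge1$, which proves the claim.

The conditional expectation of $\Phi_0$ given $\varphi_1,\dots,\varphi_J$ has supremum $\sum_{j\le J}r_j$. So $\Phi_0$ is not essentially bounded on the torus. By ergodicity, $\sup_t|f(t)|=\infty$ almost surely.

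For the upper bound, let $f_J$ be the part $j>J$ of the series, with $J\ge2$. By (\ref{position}) and (\ref{mass}),
$$\sum_{j\le J}r_j\le C_\Lambda\sqrt{\log J},\qquad\sum_{j>J}(1+\alpha_j^2)r_j^2\le C_\Lambda J^{-1/5}.$$
Hoeffding's inequality gives $c>0$, depending on the actions, such that
$$\E'\exp\big(cJ^{1/5}(|f_J(t)|^2+|f_J'(t)|^2)\big)\le C\qquad\text{for all }t .$$
For $m\in\Z$ we have $\sup_{[m,m+1]}|f_J|^2\le2\int_m^{m+1}(|f_J|^2+|f_J'|^2)\,dt$. By Jensen's inequality, the probability that this supremum exceeds $1$ is at most $Ce^{-cJ^{1/5}/2}$. Take $J=\lceil(\log|m|)^6\rceil$. These probabilities are then summable in $m$, and the Borel--Cantelli lemma gives, almost surely,
$$|f(t)|\le1+C_\Lambda\sqrt{\log\log|t|}$$
for all large $|t|$.
\end{proof}

\end{document}
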